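\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\Is}{I^{\sharp}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
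\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title[Instanton and Heegaard Floer homology of closed 3-manifolds]{Instanton and Heegaard Floer homology of closed 3-manifolds: a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kronheimer and Mrowka conjectured that the framed instanton homology of a closed $3$-manifold is isomorphic, over $\C$, to the hat version of its Heegaard Floer homology. We disprove this conjecture. First, we show that if $b_1(Y)=3$ and the triple cup product of $Y$ is nonzero, then $\Lambda^3H_1(Y)$ acts trivially on $\Is(Y)$. Second, we construct such a manifold for which $\Lambda^3H_1(Y)$ acts nontrivially on $\HF(Y)$. Finally, we use two Borromean knots to turn this difference between modules into a difference between dimensions, which occurs for one of three Dehn fillings of a knot complement.
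\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The framed instanton homology $\Is(Y)$ of a closed oriented $3$-manifold $Y$ was defined by Kronheimer-Mrowka \cite{KM11b}. It is built from the $SU(2)$-representations of $\pi_1(Y)$, whereas the Heegaard Floer homology $\HF(Y)$ of Ozsv\'ath-Szab\'o \cite{OS04a} is built from a Heegaard diagram. The conjecture \cite[Conjecture 7.24]{KM10}, applied to the complement of a ball in $Y$, predicts that
\begin{equation}\label{eq: conj}
\Is(Y;\C)\cong\HF(Y;\C).
\end{equation}
The corresponding statement for monopole Floer homology is a theorem \cite{KLT20}, and there has been a good deal of evidence for (\ref{eq: conj}).
\begin{enumerate}[(1)]
\item The Euler characteristics agree, by Scaduto \cite{Sca15} for closed manifolds and by Li-Ye \cite{LY23} for sutured manifolds. Baldwin-Li-Ye \cite{BLY23} bounded $\dim\Is(Y)$ by the number of generators of any admissible Heegaard diagram.
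\item The isomorphism holds for surgeries on many knots \cite{LPCS22,BS21} and for boundaries of almost-rational plumbings \cite{ABDS22}.
\item For $b_1(Y)>0$, Li-Ye \cite{LY22} computed $\Is(Y)$ for nontrivial circle bundles over surfaces and many other Seifert fibered spaces, and found the same dimensions as in Heegaard Floer theory.
\end{enumerate}
More recently, Ye \cite{Ye26} and Tang-Ye \cite{TY26} developed chain-level structures in instanton theory parallel to those of Heegaard Floer theory. The choice of coefficients in (\ref{eq: conj}) matters, since $2$-torsion in $\Is$ makes the statement false over $\Z$ \cite{Bha23}.

In this paper, we show that (\ref{eq: conj}) is false as stated.

\begin{thm}\label{thm: main}
There exist a closed oriented $3$-manifold $Z$ and a knot $J\subset Z$ bounding a genus-two Seifert surface such that, with complex coefficients,
\begin{align*}
\dim\Is(Z_3(J))&=\dim\Is(Z_2(J))+\dim\Is(Z),\\
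\dim\HF(Z_3(J))&<\dim\HF(Z_2(J))+\dim\HF(Z).
\end{align*}
In particular, {\rm(\ref{eq: conj})} fails for at least one of $Z$, $Z_2(J)$, and $Z_3(J)$.
\end{thm}

\begin{cor}\label{cor: main}
There is a closed irreducible $3$-manifold $Y$ with $\dim\Is(Y;\C)\neq\dim\HF(Y;\C)$. Moreover, there is no constant $c$ such that the ratio of the two dimensions lies in $[1/c,c]$ for all closed $3$-manifolds.
\end{cor}

\begin{rem}
The three manifolds in Theorem \ref{thm: main} have $b_1=8$, and the proof does not tell which of them violates (\ref{eq: conj}). It depends on a nonzero triple cup product, so it says nothing about rational homology spheres or knots in $S^3$.
\end{rem}

The proof has three independent parts. We describe them section by section.

\medskip
{\bf Section} \ref{sec: prelim}. We fix notation and collect the facts we need about the two theories.

\medskip
{\bf Section} \ref{sec: vanishing}. Both $\Is(Y)$ and $\HF(Y)$ are modules over $\Lambda^*H_1(Y)$. We prove that the triple cup product restricts the first of these modules.

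\begin{thm}\label{thm: vanishing}
Suppose $Y$ is a closed $3$-manifold with $b_1(Y)=3$ and nonzero triple cup product. Then $\Lambda^3H_1(Y;\C)$ acts as zero on $\Is(Y)$.
\end{thm}

We take one of Mu\~noz's relations \cite{Mun99} for a surface and move the surface through the $3$-manifold. The relation is null-homotopic at each moment, and an argument with the Torelli group shows that the null-homotopies fit together.

\begin{rem}
Theorem \ref{thm: vanishing} was suggested by the low-energy description of Donaldson theory, in particular by Matone's relation \cite{Mat95} and by the role of the triple cup product in the work of Mari\~no-Moore \cite{MM99}. Nothing from physics is used in the proof.
\end{rem}

{\bf Section} \ref{sec: nonvanishing}. We prove that there is no such restriction in Heegaard Floer theory.

\begin{thm}\label{thm: nonvanishing}
There is a closed $3$-manifold $Y$ with $b_1(Y)=3$ and nonzero triple cup product such that $\Lambda^3H_1(Y;\C)$ acts nontrivially on $\HF(Y)$.
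\end{thm}

We start from a nice diagram for $T^3$, enlarge it, and realize the complex of filtered endomorphisms of its Floer complex inside the Floer complex of another manifold. The local input is the acyclicity of Bruhat intervals, which was used in grid homology by Sarkar \cite{Sar12} and Manolescu-Sarkar \cite{MS21}.

\medskip
{\bf Section} \ref{sec: Borromean}. The conjecture concerns only total dimensions, so the two theorems above do not yet contradict it. The bridge is an idea of Li-Ye \cite[Section 5]{LY22}. They observed that the surgery maps of a connected sum of Borromean knots are maps of $\Lambda^*H_1$-modules, and that this forces their images to be specific submodules of the exterior algebra. We place two such knots in one manifold so that the relative position of the two submodules records the action of $\Lambda^3H_1(Y)$. This gives a cobordism with two $2$-handles whose map vanishes in one theory and not in the other. We then tie the attaching circles into the bands of a Seifert surface, in the manner of a twisted Whitehead double. The result is a single $2$-handle with the same property, and the surgery exact triangle gives Theorem \ref{thm: main}.

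\section{Preliminaries on the two Floer theories}\label{sec: prelim}

\subsection{Conventions}
Manifolds are smooth and oriented, and Floer groups have coefficients in $\C$. We write $Y_n(K)$ for the $n$-surgery on a framed knot, using the Seifert framing when $K$ is null-homologous. The \textbf{trace} $W_L$ of a framed link $L$ is the cobordism obtained by attaching $2$-handles along $L$. We use the same symbol for a class in $H_1$ and for its action on a Floer group.

\subsection{Instanton Floer homology}
All bundles are $SO(3)$-bundles. A closed connected surface is \textbf{odd} if the bundle is nontrivial on it. If each component of a closed $3$-manifold $Y$ contains an odd surface, we have Floer's relatively $\Z/8$-graded group $I(Y)$ \cite{Don02}. Let $\A(X)$ be the free graded-commutative algebra on $H_*(X;\C)$. Then $\A(Y)$ acts on $I(Y)$ through the classes $\mu(\sigma)=-\frac14p_1/\sigma$, and a cobordism $W$ with a bundle induces maps $I(W,z)$ for $z\in\A(W)$.

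The group $\Is(Y)$ is the $2$-eigenspace of $\mu(\pt)$ on $I(Y\#T^3)$, where a coordinate torus $T\subset T^3$ is odd. It is defined for any bundle on $Y$. In the statements of the introduction, the bundle is trivial.

\begin{lem}[{\cite[Sections 2, 3, and 7]{Sca15}, \cite{FS96}; see also \cite{BS23}}]\label{lem: instanton facts}
We have the following.
\begin{enumerate}[(1)]
\item For any bundle on the trace from $Y$ to $Y_n(K)$, the induced map fits into an exact triangle of $2$-handle cobordism maps
$$\Is(Y)\to\Is(Y_n(K))\to\Is(Y_{n+1}(K))\to\Is(Y),$$
for some bundle on $Y_{n+1}(K)$. If $K$ is null-homologous, there is such a triangle in which the bundles on the three $3$-manifolds are trivial.
\item If $E$ is the exceptional sphere of a blow-up $\widetilde W$ of $W$ and $z\in\A(W)$, then
$$\Is(\widetilde W,ze^{tE})=\pm\Is(W,z)\cdot\begin{cases}e^{-t^2/2}\sinh t&\text{if $E$ is odd},\\ e^{-t^2/2}\cosh t&\text{otherwise}.\end{cases}$$
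\item We have $\Is(Y\#Y')\cong\Is(Y)\otimes\Is(Y')$, compatibly with the actions of $H_1$. The module $\Is(\#^kS^1\times S^2)$ is free of rank one over $\Lambda^*H_1$.
\end{enumerate}
\end{lem}

Suppose $\Sigma$ is an odd surface of genus $g\ge1$ with a symplectic basis $\{a_i,b_i\}$. Let $\rho_g\in I(\Sigma\times S^1)$ be the relative invariant of $\Sigma\times D^2$, and put
$$\sa=2\mu(\Sigma),\qquad\sbb=-4\mu(\pt),\qquad\scc=-2\sum\mu(a_i)\mu(b_i).$$
Define polynomials by $\zeta_0=1$ and
\begin{equation}\label{eq: recursion}
\zeta_{r+1}=\sa\zeta_r+r^2\big(\sbb+(-1)^r8\big)\zeta_{r-1}+2r(r-1)\scc\,\zeta_{r-2}.
\end{equation}

\begin{lem}[{\cite{Mun99}; see \cite[Section 7]{KM10} for the comparison of gauge groups}]\label{lem: Munoz}
The eigenvalues of $\sbb$ on $I(\Sigma\times S^1)$ are $\pm8$, and we have the following.
\begin{enumerate}[(1)]
\item The summand $\cR_g$ on which $\sa$ and $\sbb-8$ are nilpotent is generated over $\A(\Sigma)$ by the component of $\rho_g$. It is the corresponding local factor of the ring
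$$\bigoplus_{k=0}^g\Lambda_0^kH_1(\Sigma)\otimes\C[\sa,\sbb,\scc]/(\zeta_{g-k},\zeta_{g-k+1},\zeta_{g-k+2}),$$
where $\Lambda^k_0$ denotes the primitive part.
\item If $g=1$, then $\rho_1$ and $\sbb\rho_1$ form a basis, $\sbb^2=64$, and $\sa$ and $H_1(\Sigma)$ act as zero.
\item If $g=2$, then $\sa\,\mu(x)\rho_2=0$ for all $x\in H_1(\Sigma)$.
\end{enumerate}
\end{lem}

By gluing, an element of $\A(\Sigma)$ that kills $\rho_g$ is a relation in any cobordism containing $\Sigma$ as an odd surface of square zero, provided the other inserted classes are disjoint from $\Sigma$.

\subsection{Heegaard Floer homology}
We use the canonical orientations of Abouzaid-Manolescu \cite{AM25}. They come from the Lie group structures of the Heegaard tori, and they apply to polygons and to sutured diagrams. Any other coherent orientation system differs from the canonical one by a character $\chi:H_2\to\{\pm1\}$ \cite{OS04a}, and we write $\HF(Y;\chi)$ for the resulting group.

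\begin{lem}[{\cite{OS04b,OS06,AM25}}]\label{lem: HF facts}
A spin$^c$ structure $\mathfrak s$ on a trace $W_L$ gives a map $F_{L,\mathfrak s}$ on $\HF$, with the following properties.
\begin{enumerate}[(1)]
\item The map intertwines the actions of loops in the two ends that are homologous in $W_L$.
\item The composition of the maps for $(L_1,\mathfrak s_1)$ and $(L_2,\mathfrak s_2)$ is a signed sum of the maps $F_{L_1\cup L_2,\mathfrak s}$ with $\mathfrak s$ restricting to $\mathfrak s_1$ and $\mathfrak s_2$. There is a single term if every class in $H^1$ of the middle manifold extends over one of the two traces.
\item There is an exact triangle as in Lemma \ref{lem: instanton facts} part (1), whose maps are signed sums of the maps above.
\item The K\"unneth isomorphism is compatible with the actions of $H_1$ and with handles attached in one summand. The module $\HF(\#^kS^1\times S^2)$ is free of rank one.
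\end{enumerate}
The same holds after twisting by the character given by intersection with a loop disjoint from $L$.
\end{lem}

We say that a $2$-handle is \textbf{cancelling} if its attaching circle meets an embedded sphere once. In its exact triangle, one group has twice the dimension of each of the others. Hence the map of a cancelling handle is surjective.

Now suppose $\cH=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is an admissible diagram of a balanced sutured manifold $M$ \cite{Juh06}. A pointed diagram of a closed manifold is treated as the special case in which a disk at the basepoint is removed. A region is \textbf{interior} if it misses $\partial\Sigma$, and domains are combinations of interior regions. Let $\Pi\cong H_2(M)$ be the group of periodic domains.

Fix a generator $\x$. A \textbf{state} is a pair $x=(\y,D)$, where $D$ is a domain from the generator $\y$ to $\x$. Its \textbf{height} at a point or region $z$ is the multiplicity $h_z(x)=n_z(D)$. We write $x\le y$ if $h_z(x)\le h_z(y)$ for all $z$. The states form a basis of the totally twisted complex $\tC(\cH)$ in the spin$^c$ structure of $\x$. This is a finitely generated free complex over $\C[\Pi]$, and its differential lowers the order.

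\begin{defn}\label{defn: summand}
A complex over $\C[\Pi]$ has a \textbf{rank-one summand} if, for some $\chi:\Pi\to\{\pm1\}$, the one-dimensional module $\C_\chi$ is a direct summand of it in the derived category, up to a shift.
\end{defn}

For $\tC(\cH)$, this property does not depend on the orientation system. If it holds for a closed manifold $Y$, then $\HF(Y;\chi)=H(\tC\otimes_{\C[\Pi]}\C_\chi)$ contains the group homology $H_*(\Pi;\C)$ as a summand. On this summand, the action of $H_1(Y;\C)=H^1(\Pi;\C)$ is the cap product. So the top exterior power of $H_1(Y;\C)$ acts nontrivially on $\HF(Y;\chi)$.

The \textbf{triple product} of three periodic domains is the triple intersection number of the corresponding closed surfaces. For a closed manifold it is Poincar\'e dual to the triple cup product.

\begin{lem}\label{lem: triple}
Smooth each periodic domain $P_i$ to a function on $\Sigma$. Up to a universal sign, the triple product is $\frac12\int_\Sigma P_1\,dP_2\wedge dP_3$.
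\end{lem}
\begin{proof}
We can smooth so that $dP_i=\xi_i+\xi_i'$, where $\xi_i$ and $\xi_i'$ are supported near $\boldsymbol\alpha$ and $\boldsymbol\beta$, respectively, and are pulled back from the normal coordinates. The closed form $(1-t)\xi_i-t\xi_i'-P_i\,dt$ on $\Sigma\times[0,1]$ extends over the $2$-handles as a pull-back from their cocores, and it is dual to the surface of $P_i$. The product of the three forms vanishes on the handles. On $\Sigma\times[0,1]$ it is $t(1-t)\,dt$ times the cyclic sum of $P_1\,dP_2\wedge dP_3$. The three terms of this sum have equal integrals by Stokes' theorem.
\end{proof}

\section{A vanishing theorem in instanton theory}\label{sec: vanishing}

In this section, we prove Theorem \ref{thm: vanishing}. Multiplication by $e^{\pi id/4}$ in degree $d$ exchanges the eigenspaces $\sbb=\pm8$ of $I(Y\#T^3)$ and rescales the action of $H_1$. So we may work with the eigenspace $\sbb=8$, which we denote by $V$.

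\subsection{A relation without a basepoint}
Let $p$ be the first Pontryagin class of the universal bundle. For a polynomial $f$ and a homology class $\sigma$ of $X$, the slant product of $f(p)$ with $\sigma$ is an element $\int_\sigma f\in\A(X)$. Write $p=\sbb+\eta_1+\eta_2+\cdots$, where $\eta_i$ has degree $i$ along $X$, and put $U=\sbb-8$. For a surface $\Sigma$, we have
\begin{equation}\label{eq: integral}
\int_\Sigma f=f'(\sbb)\nu+f''(\sbb)\Omega,\qquad\nu=\int_\Sigma\eta_2=-2\sa,\qquad\Omega=\frac12\int_\Sigma\eta_1^2=8\epsilon\,\scc.
\end{equation}
Here $\epsilon=\pm1$ is a universal sign that depends on conventions. Its value will not matter.

\begin{lem}\label{lem: first order}
In the subalgebra of $\cR_g$ generated by $\sa,\sbb,\scc$, we have
$$\nu\equiv\frac{\epsilon}{64}\Big(1-\frac{7}{128}U\Big)\Omega\pmod{U^2\Omega,\ \Omega^2}.$$
\end{lem}
\begin{proof}
Let $\mathfrak n=(\sa,\scc)$. From (\ref{eq: recursion}),
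$$\zeta_1=\sa,\qquad\zeta_2=\sa^2+U,\qquad\zeta_3=\sa^3+(64+5U)\sa+4\scc.$$
By induction, $\zeta_r\in\mathfrak n$ for odd $r$, and $\zeta_r\in(U^2)+\mathfrak n^2$ for even $r\ge4$. Modulo $U^2\mathfrak n+\mathfrak n^2$, we get
$$\zeta_5\equiv16(16+U)\zeta_3+24U\scc\equiv16(16+U)\Big((64+5U)\sa+\big(4+\tfrac3{32}U\big)\scc\Big),$$
and $\zeta_{r+2}\equiv(r+1)^2(16+U)\zeta_r$ for odd $r\ge5$. In $\cR_g$, the elements $\sa,U,\scc$ are nilpotent and $\zeta_r=0$ for large $r$. Hence $\sa\equiv-\frac1{16}(1-\frac7{128}U)\scc$. Nakayama's lemma gives $\mathfrak n=(\scc)$, and the statement follows from (\ref{eq: integral}).
\end{proof}

The element $U$ refers to a point of $\Sigma$. We need a form of the relation that involves only integrals over $\Sigma$. Put
\begin{equation}\label{eq: constants}
\kappa_2=-\frac{\epsilon}{64},\qquad\kappa_3=\frac{7\epsilon+2}{8192},\qquad\text{so that}\qquad\kappa_3-3\kappa_2^2=\frac{7\epsilon-4}{8192}\neq0.
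\end{equation}

\begin{lem}\label{lem: polynomial}
For any $G\ge1$, there are polynomials $f_1,\dots,f_n$ and $\cP\in\C[t_1,\dots,t_n]$, with $n\ge3$, such that the following hold.
\begin{enumerate}[(1)]
\item $f_k(p)\equiv(p-8)^k$ modulo $(p-8)^4$.
\item $\cP(0)=0$, and the coefficients of $t_1,t_2,t_3$ in $\cP$ are $1,\kappa_2/2,\kappa_3/6$.
\item $\cP(\int_\Sigma f_1,\dots,\int_\Sigma f_n)$ kills $\rho_g$ for all $g\le G$.
\end{enumerate}
\end{lem}
\begin{proof}
First work in $\cR_G$, and let $\ell_k=\int_\Sigma(p-8)^k=kU^{k-1}\nu+k(k-1)U^{k-2}\Omega$. By Lemma \ref{lem: first order},
$$\ell_1+\frac{\kappa_2}2\ell_2+\frac{\kappa_3}6\ell_3\in(U^2\Omega,\Omega^2).$$
For $i\ge0$ and $j\ge1$, the monomial $\ell_{i+2}\ell_2^{j-1}$ is $U^i\Omega^j$ times a unit. By descending induction on $i+j$, the monomials with $i\ge2$ or $j\ge2$ span the ideal $(U^2\Omega,\Omega^2)$. This gives a polynomial $\cP$ satisfying (2) with $\cP(\ell_1,\dots,\ell_n)=0$ in $\cR_G$.

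Choose $f_k$ to agree with $(p-8)^k$ to high order at $8$ and to vanish to high order at $-8$. Then the relation also holds on the generalized eigenspace $\sbb=-8$. To make it hold on the remaining summands, multiply $\cP$ by a polynomial in $t_1$ that equals $1$ to high order at $0$ and vanishes to high order at the nonzero eigenvalues of $\nu$. This proves (3) for $g=G$. For $g<G$, the zero section of $\Sigma\times D^2$ is homologous to an embedded surface of genus $G$, so (3) follows by gluing.
\end{proof}

\subsection{Null-homotopies of the relation}
Consider compact connected $4$-manifolds $N$ with a bundle such that $\partial N$ is nonempty and each of its components contains an odd surface. For each $N$, fix an orientation of the moduli spaces. Embeddings are understood to be covered by bundle maps. Let $\mathcal A(N)$ be the free graded-commutative algebra on the smooth singular chains of $N$, whose homology is $\A(N)$. Let $C(\partial N)$ be the Floer complex.

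\begin{lem}\label{lem: chain level}
After auxiliary choices, there is a chain map $\rho_N:\mathcal A(N)\to C(\partial N)$ that induces the relative invariants. If $\partial N$ is connected, an embedding $j:N\to\operatorname{int}N'$ gives a chain map $m_j:C(\partial N)\to C(\partial N')$ together with a homotopy $m_j\rho_N\simeq\rho_{N'}j_*$. Up to homotopy, this pair is independent of the choices on $N'\backslash j(N)$ and is compatible with composition. An isotopy of embeddings gives a homotopy of pairs that covers the induced homotopy of $j_*$.
\end{lem}
\begin{proof}
This is the usual construction of $I(W,z)$, carried out with parameters. See \cite[Section 9.2]{DK90} and \cite[Section 7.3]{Don02} for the cohomology classes, \cite[Section 3.9]{KM11a} for families of broken metrics, and \cite{Ye26} for a systematic treatment of higher homotopies. We explain why it applies to chains.

Represent $p$ by the locus where two sections of the complexified universal bundle are dependent. Use sections whose value at a point $x\in N$ and a connection $A$ depends only on the restriction of $A$ to a small ball around $x$. Given a monomial $\sigma_1\cdots\sigma_k$ in singular simplices, perturb the product map to $N^k$ so that it is transverse to all diagonals, working inductively over the faces. Count the isolated pairs consisting of an instanton and a point of the product of simplices, such that the $i$-th marked point lies on the $i$-th of $k$ generic loci. Then average over the orderings of the factors.

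There are no reducibles, because of the odd surfaces. If a bubble forms where $l\ge1$ marked points meet, then the moduli space loses $8$ dimensions, the coincidence costs $4(l-1)$ more, and at most $4l$ conditions are lost. So bubbling has codimension at least four, and it does not occur in the cut-down spaces of dimension at most one, with or without parameters. Their ends come from broken trajectories, faces of the simplices, and faces of the parameter space.

With no parameter, this shows that $\rho_N$ is a chain map. The map $m_j$ counts instantons on the complement of $j(N)$, oriented compatibly with gluing, and stretching along $j(\partial N)$ gives the homotopy. The remaining statements come from two-parameter families, given either by two stretchings or by one stretching and a path of choices. An isotopy of embeddings extends to an ambient isotopy, so it is a path of choices.
\end{proof}

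Fix $G$ and the polynomials in Lemma \ref{lem: polynomial}. The Alexander-Whitney diagonal lifts $\sigma\mapsto\int_\sigma f_k$ to a natural chain map from singular chains to $\mathcal A(N)$. So a $2$-cycle $c$ gives a cycle $\cP(c)\in\mathcal A(N)$. A $3$-chain $b$ gives a chain
\begin{equation}\label{eq: transgression}
\cP(c,b)=\sum_k\Big(\int_0^1\frac{\partial\cP}{\partial t_k}(c+s\,\partial b)\,ds\Big)\int_bf_k
\end{equation}
with boundary $\cP(c+\partial b)-\cP(c)$. This is the integral over $[0,1]$ of $\cP$ applied to a cycle whose coefficients are polynomial differential forms. The same construction over a triangle shows that, modulo boundaries, $\cP(c,b)$ is additive under concatenation and depends only on $b$ modulo boundaries.

\begin{defn}
Let $\cT(N,c)$ be the set of odd chains $\eta\in C(\partial N)$ with $d\eta=\rho_N(\cP(c))$, modulo boundaries. Here parity is measured relative to $\rho_N(1)$.
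\end{defn}

If $\cT(N,c)$ is nonempty, it is an affine space over the odd part of $I(\partial N)$. A $3$-chain $b$ gives a \textbf{transport} $\cT(N,c)\to\cT(N,c+\partial b)$, by adding $\rho_N(\cP(c,b))$. By Lemma \ref{lem: chain level}, embeddings induce affine maps that commute with transports and respect composition. The maps of isotopic embeddings differ by the transport along the chain swept out by $c$. If $H_3(N)=0$, the transports canonically identify the spaces $\cT(N,c)$ for all $c$ in one homology class.

For an odd surface $\Sigma$ of genus at most $G$, write $\cT(\Sigma)=\cT(\Sigma\times D^2,[\Sigma])$. It is nonempty by Lemma \ref{lem: polynomial}. For a torus it is a single point, by Lemma \ref{lem: Munoz} part (2).

\subsection{The action of the mapping class group}
Suppose $5\le g\le G$. The substitution $\sbb=8$, $\sa=-\scc/16$ sends $\zeta_r$ into $(\scc^2)$ for all $r\ge2$. By Lemma \ref{lem: Munoz}, it defines a surjection
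\begin{equation}\label{eq: quotient}
I(\Sigma\times S^1)\to\cR_g\to\Lambda^*H_1(\Sigma)/\Lambda^{\ge4}H_1(\Sigma).
\end{equation}
Let $\overline\cT(\Sigma)$ be the resulting quotient of $\cT(\Sigma)$. It is an affine space over $Q=(\Lambda^1\oplus\Lambda^3)H_1(\Sigma;\C)$.

The isotopy classes of bundle automorphisms covering orientation-preserving diffeomorphisms of $\Sigma$ act affinely on $\overline\cT(\Sigma)$. The linear part is the usual action on $Q$, since $\rho_g$ is fixed. The classes covering the trivial mapping class form a finite group. It acts by translations, and hence trivially. So the mapping class group of the closed surface $\Sigma$ acts on $\overline\cT(\Sigma)$.

\begin{prop}\label{prop: fixed point}
If $g\ge5$ and $G=2g+1$, this action has a fixed point.
\end{prop}
\begin{proof}
An element $\phi$ of the Torelli group acts by a translation $\delta(\phi)\in Q$, and $\delta$ is an equivariant homomorphism. We first show that $\delta=0$. By Johnson \cite{Joh79}, it suffices to consider a bounding pair map $\phi=T_aT_{a'}^{-1}$. Let $S_1,S_2$ be the two sides of $a\cup a'$, and orient $a$ as part of $\partial S_1$. Let $\omega_i\in\Lambda^2H_1$ be the symplectic element of $S_i$, which is well defined after multiplication by $a$.

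Start with a surface of genus $G$ on which both sides have genus $g$. The element $\delta(\phi)$ is fixed by the mapping classes supported in either side, including $T_a$. So it has the form
$$a\wedge(u_0+u_1\omega_1+u_2\omega_2),\qquad u_i\in\C.$$
It is also fixed by a rotation that exchanges the two sides and reverses each of $a$ and $a'$. Hence $u_0=0$ and $u_2=-u_1$.

Now take any bounding pair on $\Sigma$. Adding trivial handles inside $\Sigma\times[0,1]$ produces the symmetric configuration of genus $G$. The inclusion of its neighborhood into $\Sigma\times D^2$ commutes with the two Dehn twists. Therefore
$$\delta(T_aT_{a'}^{-1})=u_1\,a\wedge(\omega_1-\omega_2)$$
for every bounding pair on $\Sigma$, with the same constant $u_1$. Choose three disjoint curves $a_1,a_2,a_3$ in one nonzero class $a$ that cut $\Sigma$ into pieces of positive genus, with symplectic elements $\omega_1,\omega_2,\omega_3$. Apply $\delta$ to the identity
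$$(T_{a_1}T_{a_2}^{-1})(T_{a_2}T_{a_3}^{-1})(T_{a_3}T_{a_1}^{-1})=1.$$
We obtain $-u_1\,a\wedge(\omega_1+\omega_2+\omega_3)=0$, so $u_1=0$.

Thus the action factors through $Sp(2g,\Z)$. The central element $-1$ acts on $Q$ as $-1$, so it has a unique fixed point in $\overline\cT(\Sigma)$. This point is fixed by the whole group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: vanishing}]
Let $X=Y\#T^3$. The group $H_1(T^3;\Q)$ is spanned by loops on odd tori, so it acts as zero on $V$. In particular, $\Lambda^{\ge4}H_1(X)$ acts as zero on $V$. The elements $U$ and $\int_Tf_k$ also act as zero, by Lemma \ref{lem: Munoz} part (2).

Write $X=C_1\cup C_2$, where the $C_i$ are compression bodies with common boundary $T\sqcup\Sigma$, and $\Sigma$ has genus $g\ge5$. Take $G=2g+1$. Let $h_T$ be the point of $\cT(T)$, and let $h_\Sigma\in\cT(\Sigma)$ lift the fixed point of Proposition \ref{prop: fixed point}. Let $N_i\subset X\times[0,1]$ be a regular neighborhood of $C_i\times\{\frac12\}$. Since $H_3(N_i)=0$, the images of $h_\Sigma$ and $h_T$ have a well-defined difference in $I(\partial N_i)$. Let $k_i$ be its component in the eigenspace $\sbb=8$.

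{\bf Claim}. We have $k_i\in\Lambda^{\ge4}H_1(C_i)\cdot\rho$, where $\rho$ is the component of $\rho_{N_i}(1)$.

\begin{proof}[Proof of Claim]
We have $\partial N_i=T^3\#(\#^{g-1}S^1\times S^2)$, so the eigenspace is free of rank one over $\Lambda^*H_1(C_i,T)$. An embedding of $N_i$ in $T\times D^2$ sends $\rho$ to a nonzero element of a module on which $H_1$ acts trivially. So $\rho$ is a generator. The elements $U$, $\sa$, and $\scc$ of $\Sigma$ act as zero on this eigenspace, because $\Sigma$ is homologous to $T$. Hence the class of $k_i$ modulo $\Lambda^{\ge4}$ depends only on the image of $h_\Sigma$ in $\overline\cT(\Sigma)$.

The manifold $C_i$ is a boundary connected sum of $T\times[0,1]$ and solid tori, so it has a diffeomorphism that acts as $-1$ on $H_1(\Sigma)$. This diffeomorphism lifts to the bundle. It fixes $h_T$, $\rho$, and the image of $h_\Sigma$, and hence the class of $k_i$. But it acts as $-1$ on odd elements, so this class is zero.
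\end{proof}

Now transport the image of $h_T$ in $\cT(X\times[0,1],T)$ along $C_1$ and then along $C_2$. The total transport is the translation by an endomorphism of $I(X)$. On $V$, this endomorphism is the image of $k_1-k_2$, which is zero by the claim. On the other hand, it is given by (\ref{eq: transgression}) with $c=T$ and $b=\pm[X]$. By Lemma \ref{lem: polynomial}, we obtain
$$\int_X\Big(\eta_3+\kappa_2\,\eta_1\eta_2+\frac{\kappa_3}6\,\eta_1^3\Big)=0\quad\text{on }V.$$

The operator $\int_X\eta_3=-4\mu(X)$ is zero. Indeed, up to a constant it counts isolated trajectories, weighted by the drop of the Chern-Simons functional. By the index formula, the drop along an index-one trajectory from $a$ to $b$ has the form $\varphi(a)-\varphi(b)+c$ for a function $\varphi$ on the generators and a constant $c$. So the operator is a combination of $[\varphi,d]$ and $d$.

Let $\gamma_1,\gamma_2,\gamma_3$ be a basis of $H_1(Y)$ modulo torsion, and let $\Sigma_1,\Sigma_2,\Sigma_3$ be dual surfaces. We are left with
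\begin{equation}\label{eq: relation}
\kappa_2\int_X\eta_1\eta_2+\frac{\kappa_3}6\int_X\eta_1^3=0\quad\text{on }V.
\end{equation}
The first integral is a nonzero multiple of $\sum\gamma_i\,\mu(\Sigma_i)$. The second is a nonzero multiple of $\gamma_1\gamma_2\gamma_3$, since the triple cup product is nonzero.

Decompose $V$ into simultaneous generalized eigenspaces of the $\mu(\Sigma_i)$. On a summand where $\mu(\Sigma_1)$ is invertible, multiplying (\ref{eq: relation}) by $\gamma_2\gamma_3$ gives $\gamma_1\gamma_2\gamma_3=0$, and likewise for the other indices. On the summand where all three are nilpotent, apply Lemma \ref{lem: first order} to a connected surface in the odd class $[\Sigma_i]+[T]$. Since $U$ and $\Omega^2$ act as zero, we get $\int_{\Sigma_i}\eta_2=-\frac{\kappa_2}2\int_{\Sigma_i}\eta_1^2$. Then (\ref{eq: relation}) becomes $(\kappa_3-3\kappa_2^2)\int_X\eta_1^3=0$, and the theorem follows from (\ref{eq: constants}).
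\end{proof}

\section{A non-vanishing theorem in Heegaard Floer theory}\label{sec: nonvanishing}

In this section, we prove Theorem \ref{thm: nonvanishing}. We use the theorem of Sarkar-Wang \cite{SW10}, in its sutured form \cite{Juh08}: if all interior regions of a diagram are bigons or squares, then the differential counts empty embedded bigons and rectangles, each with coefficient $\pm1$.

\subsection{A diagram with three commuting loops}

\begin{prop}\label{prop: diagram}
There is an admissible sutured diagram $\cH=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ with the following properties.
\begin{enumerate}[(1)]
\item $\Sigma$ is a Euclidean surface with bands attached. Outside the bands, the $\alpha$-curves are horizontal and the $\beta$-curves are vertical. Every interior region is a rectangle, and it is crossed by a horizontal arc and a vertical arc with ends on $\partial\Sigma$.
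\item $\Pi$ has a basis $P_1,P_2,P_3$ with nonzero triple product.
\item The curves are divided into three families. For the $i$-th family, there is a closed sequence of generators in which consecutive terms are connected, in one direction or the other, by an embedded rectangle. The rectangles need not be empty, and their signed sum is a positive multiple of $P_i$.
\item Each component of a union of at most three of these rectangles lies in a Euclidean chart in which distinct curves lie on distinct lines.
\end{enumerate}
\end{prop}
\begin{proof}
{\bf Step 1}. The $3$-torus is the $0$-surgery on the Borromean rings, which are the closure of a pure $3$-braid. So it has an open book whose page is a disk with three holes. By Plamenevskaya \cite[Theorem 1]{Pla07}, the associated genus-three diagram can be arranged so that all regions except the basepoint region are bigons or squares. Each $\alpha_i$ meets $\beta_i$ at a \emph{special crossing}, where two opposite quadrants belong to the basepoint region. There is a basis of periodic domains with $\partial P_i=\alpha_i-\beta_i$.

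Remove a disk at the basepoint. Take a double cover branched at the centers of the bigons, such that each $\alpha_i$ has connected preimage. This is possible because the $\alpha_i$ and the small loops around the centers are independent in the mod $2$ homology of the punctured surface. In the cover, all interior regions are squares. We call the lifted curves the \emph{old curves}, and we still write $P_i$ for the lifted domains. Their triple product is nonzero by Lemma \ref{lem: triple}. Every old curve passes through a special crossing. So the coefficient of each lift of $\beta_i$ in a periodic domain is determined by that of the lift of $\alpha_i$, and the $P_i$ remain a basis.

{\bf Step 2}. Let $S$ be the union of the squares and a thin neighborhood of the old curves. Give it a Euclidean structure in which the squares and edges have unit size, the $\alpha$-curves are horizontal, and the $\beta$-curves are vertical. Each side of each old curve faces a boundary region along some edge, and we can use different edges for the two sides. At the midpoint of that edge, mark a perpendicular \emph{slit} from the curve to $\partial S$. A horizontal or vertical leaf runs parallel to an old curve. So, unless it is an old curve, it ends on $\partial S$ or on a slit in both directions.

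We write $P_i$ as a signed sum of very small rectangles in the interior of $S$ that meet the slits at most at their inner endpoints. Divide each old curve in $\partial P_i$ into short segments at generic points. For each segment, choose a small rectangle that has the segment as a side and lies on a side of the curve where there is no slit. Give it the sign for which its boundary agrees with $\partial P_i$ along the segment. After subtracting these rectangles from $P_i$, we get a function that jumps only along generic leaves and vanishes near the slits and $\partial S$. Cut its support into small rectangles by further generic leaves. List all the rectangles as $r_1,\dots,r_m$, so that those along each old curve appear in their order along that curve.

{\bf Step 3}. Put one point on each old curve in $\partial P_i$, at the start of its first segment. Put $m$ points at each corner of the $r_j$ that is not on an old curve. A signed rectangle acts on such a configuration by moving two points from one pair of opposite corners to the other pair. The moves $r_1,\dots,r_m$ can be performed in order. They return the configuration to itself, because $P_i$ has no corners, and each old curve carries exactly one point throughout.

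Replace each generic leaf that carries $k$ points by $k$ nearby parallel leaves, and distribute the points so that each leaf has one. Every move is then realized by a rectangle close to the original one. Repeat the sequence of moves. There are finitely many configurations, so some configuration recurs after a positive number of rounds. This gives the closed sequence for the $i$-th family. We use different generic leaves for different $i$.

{\bf Step 4}. Cut $S$ along the slits, stopping much closer to the old curves than any of the chosen leaves. Close up each chosen leaf by attaching a band that joins its two ends. This gives $\cH$. Each curve carries one point, so there are as many $\alpha$-curves as $\beta$-curves. Each side of each curve can be joined to $\partial\Sigma$ without crossing a curve of the same type, so $\cH$ is a balanced sutured diagram.

The new curves have boundary regions on both sides, so they do not occur in the boundary of a periodic domain. This proves (2), and it shows that the sum in (3) is a multiple of $P_i$. A domain $\sum n_jP_j$ takes both values $\pm n_i$ at a special crossing of the $i$-th family, so $\cH$ is admissible. The interior regions are flat and have convex right-angled corners, so they are rectangles. Finally, (4) holds if the rectangles are small enough and the leaves are generic; the charts are taken in $S$ before it is cut.
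\end{proof}

\subsection{The complex of filtered endomorphisms}
Let $\x$ be the union of the initial generators of the three sequences, and write $\tC=\tC(\cH)$. For states $x\le y$, the interval $[x,y]$ spans a subquotient complex of $\tC$.

\begin{lem}\label{lem: Bruhat}
Suppose $x<y$, and the domain from $y$ to $x$ is supported in a union of at most three of the rectangles in Proposition \ref{prop: diagram}. Then the complex of $[x,y]$ is acyclic.
\end{lem}
\begin{proof}
The interval is a product over the components of the support. Place one component in a chart, and draw the horizontal and vertical lines through the points of $y$ that it contains. For $z\in[x,y]$, the boundary of the domain from $y$ to $z$ consists of segments of these lines starting at points of $y$. So $z$ determines a permutation in this planar grid. Conversely, suppose a permutation has its domain between zero and the domain from $y$ to $x$. Then its boundary segments stay in the support, so they lie on curves of $\cH$, and the permutation comes from a state.

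Positivity of domains in a planar grid is the rank criterion for the Bruhat order, and empty rectangles are the covering relations. Hence $[x,y]$ is a Bruhat interval in a product of symmetric groups. By Bj\"orner \cite{Bjo84}, it is the face poset of a regular cell decomposition of a ball, with $x$ as the empty face. The coefficients of the differential are $\pm1$ on the covering relations and satisfy $\partial^2=0$, so they are incidence numbers. The complex therefore computes the reduced homology of a ball.
\end{proof}

Let $\tC^\vee$ be the complex spanned by the dual basis $\{y^*\}$. Let $\cE\subset\tC\otimes_\C\tC^\vee$ be the subcomplex spanned by the elements $x\otimes y^*$ with $x\le y$. With the diagonal action, $\cE$ is free over $\C[\Pi]$, and it is finitely generated by admissibility.

\begin{prop}\label{prop: summand}
The complex $\cE$ has a rank-one summand.
\end{prop}
\begin{proof}
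The derived dual of the trivial $\C[\Pi]$-module $\C$ is a shift of $\C$. So it suffices to treat $\cD=\operatorname{Hom}_{\C[\Pi]}(\cE,\C[\Pi])$. This complex has a basis of pairs $(x,y)$ with $x\le y$. Its differential raises $x$ or lowers $y$, and it omits the pairs that are no longer ordered. Pairing with the identity of $\tC$ gives a $\Pi$-invariant chain map $\operatorname{tr}:\cD\to\C$, with $\operatorname{tr}(x,x)=\pm1$.

The three sequences in Proposition \ref{prop: diagram} move disjoint sets of points, so they can be run independently. This assigns a state $x_v$ to each $v\in\Z^3$. A finite-index subgroup $\Pi_0\subset\Pi$ acts on $\Z^3$ by translations, and the assignment is $\Pi_0$-equivariant. For a cell $\sigma$ of the standard cubical structure on $\R^3$, the states at its vertices have a least element $x_\sigma^-$ and a greatest element $x_\sigma^+$. These differ by a sum of at most three rectangles.

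Let $\cD_\sigma\subset\cD$ be the subcomplex spanned by the pairs with $x^-_\sigma\le x\le y\le x^+_\sigma$. If $\sigma'$ is a face of $\sigma$, then $\cD_{\sigma'}\subset\cD_\sigma$. Filter $\cD_\sigma$ by $y$. By Lemma \ref{lem: Bruhat}, all the graded pieces are acyclic except the one with $y=x_\sigma^-$. Hence $\operatorname{tr}:\cD_\sigma\to\C$ is a quasi-isomorphism.

By induction on the dimension of cells, we can now construct a $\Pi_0$-equivariant chain map from the cellular chains of $\R^3$ to $\cD$ that sends each $\sigma$ into $\cD_\sigma$, and whose composition with $\operatorname{tr}$ is the augmentation. Inducing from $\Pi_0$ to $\Pi$ gives maps
$$\C[\Pi/\Pi_0]\to\cD\to\C$$
in the derived category. Their composition is the augmentation, which splits over $\C$.
\end{proof}

\subsection{Realization by a sutured manifold}
The next lemma is a version, for several basepoints, of the large surgery argument of Ozsv\'ath-Szab\'o \cite[Section 4]{OS04c}.

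\begin{lem}\label{lem: winding}
Suppose $\cH_1$ is an admissible sutured diagram with a generator $\x$, and $z_1,\dots,z_N$ are points away from the curves. Suppose there are $c_k>0$ such that $\sum c_kn_{z_k}(P)=0$ for all periodic domains $P$. Let $\Pi^*$ be the group of periodic domains with all $n_{z_k}=0$. Then there is an admissible sutured diagram $\cH^*$ whose group of periodic domains is $\Pi^*$, with the same triple product, such that $\tC(\cH^*)$ is homotopy equivalent over $\C[\Pi^*]$ to the subcomplex of $\tC(\cH_1)$ on which all $h_{z_k}\le0$.
\end{lem}
\begin{proof}
Write $\cH_1=(\Sigma_1,\boldsymbol\alpha,\boldsymbol\beta)$. Remove a small disk next to each $z_k$, and let $m_k$ be a circle around the hole that separates it from $z_k$. Join the holes to $\partial\Sigma_1$ by disjoint arcs that avoid $\boldsymbol\alpha$, and close them up with new bands to get curves $\alpha_k^*$. Construct curves $\delta_k$ in the same way from arcs that avoid $\boldsymbol\beta$. After $\delta_k$ crosses $m_k$, let it spiral $n$ times around the hole, meeting $\alpha_k^*$ at points $p_{k,0},\dots,p_{k,n-1}$. Put $\boldsymbol\alpha^*=\boldsymbol\alpha\cup\{\alpha^*_k\}$ and $\boldsymbol\beta^*=\boldsymbol\beta\cup\{m_k\}$. Let $\boldsymbol\delta$ consist of the $\delta_k$ and small translates of the $\beta$-curves.

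We choose the direction of the spiral and the position of $z_k$ next to $m_k$ as in \cite{OS04c}. Then $z_k$ lies in a boundary region for both $(\boldsymbol\alpha^*,\boldsymbol\delta)$ and $(\boldsymbol\delta,\boldsymbol\beta^*)$, and the small triangle with vertex $p_{k,j}$ covers $z_k$ exactly $j$ times. Let $\cH^*$ be the diagram $(\boldsymbol\alpha^*,\boldsymbol\delta)$, with the generator $\x^*$ formed from $\x$ and the points $p_{k,0}$. The curves $\alpha^*_k$ and $\delta_k$ have boundary regions on both sides, so they do not occur in periodic domains. Together with Lemma \ref{lem: triple}, this gives the statements about periodic domains and admissibility.

In $(\boldsymbol\alpha^*,\boldsymbol\beta^*)$, slide the $\beta$-curves that meet $\alpha_k^*$ along its band and over $m_k$, and then destabilize. We recover $\cH_1$ with some extra bands. These moves do not cross the points $z_k$, so they preserve the filtered homotopy type. We may therefore replace $\cH_1$ by $(\boldsymbol\alpha^*,\boldsymbol\beta^*)$.

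{\bf Claim}. For large $n$, every generator of $\cH^*$ in the spin$^c$ structure of $\x^*$ meets each $\delta_k$ at one of the points $p_{k,j}$.

\begin{proof}[Proof of Claim]
The hypothesis on the $c_k$ gives a closed $1$-form on the punctured surface with period $c_k$ on $m_k$ and period zero on the curves in $\boldsymbol\alpha\cup\boldsymbol\beta$. Extend it over the bands so that it has period zero on $\alpha_k^*$ and $\delta_k$. Choose a primitive along each curve of $\cH^*$, vanishing at $p_{k,0}$ in the case of $\delta_k$. For a generator, add up the differences of the two primitives at its points. By Stokes' theorem, the sum depends only on the spin$^c$ structure. Up to a sign and an error bounded independently of $n$, it equals $\sum c_kj_k$, where $j_k\ge0$ is the number of turns of $\delta_k$ before the point of the generator. So the $j_k$ are bounded.
\end{proof}

Now count holomorphic triangles for $(\boldsymbol\alpha^*,\boldsymbol\delta,\boldsymbol\beta^*)$ with one vertex at the top generator of $(\boldsymbol\delta,\boldsymbol\beta^*)$. Let $\Delta$ be the small triangle at $\x^*$. Given a state $(\y^*,D^*)$ and a triangle $\psi$ from $\y^*$ to $\y$, the chain $D^*+\Delta-\psi$ is, modulo $(\boldsymbol\delta,\boldsymbol\beta^*)$-periodic domains, a unique domain $D$ from $\y$ to $\x$. So the count lifts to a $\Pi^*$-equivariant chain map of twisted complexes. Since $n_{z_k}(D)=-n_{z_k}(\psi)$, its image lies in the stated subcomplex.

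The function $\sum c_kh_{z_k}$ takes finitely many values on states, so each $h_{z_k}$ is bounded on this subcomplex. By the claim, for large $n$ the small triangles give a bijection between the states of $\cH^*$ and the states in the subcomplex, with $p_{k,j}$ corresponding to $h_{z_k}=-j$. Each small triangle contributes $\pm1$. Choose an area form for which periodic domains have area zero and the spirals and thin regions are very small. All other triangles then have larger area. So the chain map is triangular with diagonal entries $\pm1$, and it is an isomorphism onto the subcomplex.
\end{proof}

\begin{prop}\label{prop: sutured}
There is a balanced sutured manifold $M$ with $H_2(M)\cong\Z^3$ and nonzero triple product whose twisted complex has a rank-one summand.
\end{prop}
\begin{proof}
Let $\cH'=(-\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$. For a suitable orientation system, $\tC(\cH')=\tC^\vee$ \cite[Section 2]{OS04b}, and the heights of $y^*$ are the negatives of those of $y$.

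For each interior region $A$ of $\cH$, choose a vertical arc through $A$ in $\Sigma$ and a horizontal arc through its copy in $-\Sigma$, as in Proposition \ref{prop: diagram} part (1). We take all of these arcs to be disjoint. Join an end of the first arc to an end of the second by a band, and make a hole in the middle of the band. Extend both arcs to the hole and shorten them slightly at their far ends. Add a $\beta$-curve $b_A$ that bounds a thin neighborhood of the hole and the vertical arc, and an $\alpha$-curve $a_A$ that bounds a thin neighborhood of the hole and the horizontal arc. The two curves meet at two points and cobound two long bigons. Place $z_A\in A$ inside the first bigon, and place $z_A'$ in the copy of $A$ inside the second. Call the resulting diagram $\cH_1$.

The original $\beta$-curves of $\Sigma$ meet only the original $\alpha$-curves of $\Sigma$, so in any generator they use all of them. Hence $b_A$ is paired with $a_A$. The periodic domains of $\cH_1$ are sums of those of $\cH$, those of $\cH'$, and multiples of the differences $Q_A$ of the two bigons. In particular, $\cH_1$ is admissible. Its interior regions are bigons and squares, so its differential counts the empty rectangles of $\cH$ and $\cH'$ and the long bigons. For each of these, the linearized operator and the framings of the tori split into the part from the moving coordinates and constant strips. So the canonical signs are those of a tensor product. After twisting by a sign character, we have
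$$\tC(\cH_1)=\tC\otimes\tC^\vee\otimes\bigotimes_AL_A,$$
where $L_A$ has a basis $\{v_j,e_j\}_{j\in\Z}$ with $\partial e_j=v_j-v_{j+1}$. The contributions of $v_j$ and $e_j$ to $(h_{z_A},h_{z'_A})$ are $(j,-j)$ and $(j+1,-j)$.

Consider the subcomplex on which all $h_{z_A}\le0$ and all $h_{z_A'}\le0$. Over $x\otimes y^*$, its part in $L_A$ is the cellular chain complex of the interval $[-h_A(y),-h_A(x)]$. This interval is nonempty for every $A$ exactly when $x\le y$. So the augmentations of the $L_A$ give a quasi-isomorphism from this subcomplex to $\cE$.

By admissibility of $\cH$, there are $c_A>0$ with $\sum c_An_A(P)=0$ for all $P\in\Pi$. Give both $z_A$ and $z_A'$ the weight $c_A$, and apply Lemma \ref{lem: winding}. The group $\Pi^*$ consists of the domains $(P,-P)-\sum n_A(P)Q_A$ for $P\in\Pi$, and it acts diagonally on $\cE$. By Proposition \ref{prop: summand}, we get a rank-one summand.

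It remains to compute the triple product. The classes $Q_A$ are represented by spheres, so they contribute nothing. By Lemma \ref{lem: triple}, the domains $-P_i$ on $-\Sigma$ have the same triple product as the domains $P_i$ on $\Sigma$. So the triple product on $\Pi^*$ is twice that on $\Pi$.
\end{proof}

\subsection{Passing to a closed manifold}

\begin{lem}\label{lem: closed}
There is a closed $3$-manifold $Y$ with $b_1(Y)=3$ and nonzero triple cup product whose twisted complex has a rank-one summand.
\end{lem}
\begin{proof}
Take $M$ from Proposition \ref{prop: sutured}. After attaching product $1$-handles, we may assume that the suture is connected, so that $R_\pm$ are once-punctured surfaces of the same genus $g$. Glue $R_+$ to $R_-$ and fill in the boundary torus. We get a knot $K\subset Y_0$ with a genus $g$ Seifert surface whose complement is $M$. The graphs of the gluing maps are Zariski dense among the Lagrangian subspaces of $H_1(\partial M;\Q)$. So we can choose the graph to be transverse to the kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$. The Mayer-Vietoris sequence then gives $H_2(Y_0)=H_2(M)$.

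By Juh\'asz \cite{Juh08}, the complex $\widehat{CFK}(Y_0,K)$ is acyclic in Alexander gradings greater than $g$, and its part $\mathsf T$ in grading $g$ is the complex of $M$. This identification matches domains, so it holds with twisted coefficients (see also \cite{Ni14}). The same is true of the K\"unneth and large surgery isomorphisms of \cite[Theorems 7.1 and 4.4]{OS04c}, which count triangles.

The complex $CFK^\infty$ of the figure-eight knot has a summand with four generators arranged in a square. Let $C$ be its tensor product with $CFK^\infty(Y_0,K)$, and let $Y$ be a large surgery on the connected sum of $K$ with the figure-eight knot. Then $C\{\max(i,j-g)\ge0\}$ is a summand of $CF^+(Y)$. Its quotient $C\{i\ge0\}$ is acyclic, since the square is contractible as an $i$-filtered complex. The kernel $C\{i<0,\,j\ge g\}$ has the quasi-isomorphic subcomplex $C\{i=-1,\,j=g\}\simeq\mathsf T$, on which the $U$-action is zero. Hence $\mathsf T\oplus\mathsf T[1]$ is a summand of the twisted complex $\widehat{CF}(Y)$. Finally, $H_2(Y)=H_2(M)$, and the triple products agree.
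\end{proof}

We still have to remove the character in Definition \ref{defn: summand}. We use a ribbon rational homology cobordism, following the idea of Daemi-Lidman-Vela-Vick-Wong \cite{DLVW22}.

\begin{proof}[Proof of Theorem \ref{thm: nonvanishing}]
For $Y$ as in Lemma \ref{lem: closed}, there is a character $\chi$ such that $\gamma_1\gamma_2\gamma_3\neq0$ on $\HF(Y;\chi)$, where the $\gamma_i$ form a basis of $H_1(Y)$ modulo torsion. If $\chi$ is trivial, we are done. Otherwise, choose the basis so that $\chi(P)=(-1)^{P\cdot\gamma_1}$.

Let $Y_1=Y\#S^1\times S^2$, with new circle $\gamma_0$. Let $Y'$ be an integral surgery on a knot $k\subset Y_1$ in the primitive class $\gamma_1-2\gamma_0$. Then $H_2(Y')$ consists of the classes in $H_2(Y_1)$ that have zero intersection with $k$. It follows that $b_1(Y')=3$, that the triple cup product of $Y'$ is nonzero, and that $\chi$ is trivial on $H_2(Y')$.

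Let $e$ be a $0$-framed meridian of $k$. The trace of $k\cup e$ goes from $Y_1$ to $Y_1$, and we twist its maps by $\chi$. If we attach $e$ first, we create a new summand $S^1\times S^2$ with circle $x$, and the image of the map is the image of the action of $x$. The handle $k$ is then cancelling, and it makes $x$ homologous to $\pm(\gamma_1-2\gamma_0)$. So the composition has image $(\gamma_1-2\gamma_0)\HF(Y_1;\chi)$, which is not killed by $\gamma_0\gamma_2\gamma_3$. Hence $\gamma_0\gamma_2\gamma_3F_{k\cup e,\mathfrak s}\ne0$ for some $\mathfrak s$.

If we attach $k$ first, then Lemma \ref{lem: HF facts} part (2) shows that $F_{k\cup e,\mathfrak s}$ factors through $\HF(Y')$. So $\gamma_0\gamma_2\gamma_3$ acts nontrivially on $\HF(Y')$, and $Y'$ is the required manifold.
\end{proof}

\section{Surgeries on Borromean knots and their plumbings}\label{sec: Borromean}

In this section, we deduce Theorem \ref{thm: main} from Theorems \ref{thm: vanishing} and \ref{thm: nonvanishing}.

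\subsection{Surfaces of genus two}
We begin with three lemmas in instanton theory. The first one shows that the map for the $2$-surgery on a sum of two Borromean knots kills the augmentation ideal of $\Lambda^*H_1$. Without inserted classes, this follows for the map in the exact triangle from the dimensions in \cite[Theorem 1.1]{LY22}, which show that it has rank one. We need to allow inserted classes.

\begin{lem}\label{lem: tight}
Suppose a cobordism $W$, with any bundle, contains a closed genus-two surface $\Sigma$ with $\Sigma\cdot\Sigma=2$. Then $\Is(W,xz)=0$ for all $x\in H_1(\Sigma)$ and $z\in\A(W)$.
\end{lem}
\begin{proof}
It suffices to show that $f(t)=\Is(W,xze^{t\Sigma})$ vanishes when $z$ is a product of classes disjoint from $\Sigma$. Blow up twice, and choose the bundle so that $E_1$ and $\widetilde\Sigma=\Sigma-E_1-E_2$ are odd. By Lemma \ref{lem: Munoz} part (3), the series $\Is(\widetilde W,xze^{t\widetilde\Sigma})$ is constant. By the blow-up formula, it is $f(t)$ times a nonzero series that vanishes at $t=0$. Hence $f=0$.
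\end{proof}

For $p\ge1$, let $S^3_p$ be the $p$-surgery on the unknot. For a closed $3$-manifold $N$, let $D_p$ be the cobordism from $N\#S^3_p$ to $N$ given by a $0$-framed meridian of this unknot. It contains a sphere $S_p$ of square $-p$.

\begin{lem}\label{lem: sphere}
For any bundle on $D_p$, the maps $\Is(D_p,S_p^k)$ for $k\ge0$ have no common kernel.
\end{lem}
\begin{proof}
For $p=1$, this is the blow-up formula. Suppose $p>1$ and $y$ lies in the common kernel. By the exact triangle, $y$ is the image of some $y'\in\Is(N\#S^3_{p-1})$. The composite cobordism from $N\#S^3_{p-1}$ to $N$ is a blow-up of $D_{p-1}$, in which $S_p=S_{p-1}\pm E$. By the blow-up formula, $\Is(D_{p-1},e^{tS_{p-1}})y'=0$. So $y'=0$ by induction.
\end{proof}

\begin{lem}\label{lem: plumbing}
Suppose $J\subset Z$ bounds a genus-two Seifert surface $F$. Suppose $L$ is a link of non-separating curves on distinct parallel copies of $F$, each with framing one less than the surface framing. If $\Is(W_L)=0$ for the trivial bundle, then
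$$\dim\Is(Z_3(J))=\dim\Is(Z_2(J))+\dim\Is(Z).$$
\end{lem}
\begin{proof}
Let $W_n$ be the trace of the $n$-surgery on $J$. Give $W_0$ the bundle dual to the cocore of its handle, so that the capped surface $\widehat F\subset Z_0(J)$ is odd. Attach the handles of $L$ to $Z_0(J)$ one at a time. In the exact triangle of each handle, the third manifold is obtained by surgery with the surface framing. There $\widehat F$ is homologous to an odd torus, so $\mu(\widehat F)=0$. Hence the map of $L$ on $\Is(Z_0(J))$ is injective on the generalized eigenspaces of $\mu(\widehat F)$ with nonzero eigenvalues. Its composition with $\Is(W_0)$ is zero, since we can attach $L$ first. Therefore $\mu(\widehat F)$ is nilpotent on the image of $\Is(W_0)$.

Now give $W_2$ any bundle that is trivial on $Z$. Let $\Sigma\subset W_2$ be the capped surface and let $f(t)=\Is(W_2,e^{t\Sigma})$. The double blow-up $\widetilde W$ of $W_2$ is the union of $W_0$ and two handles along $(-1)$-framed meridians. Here $\widehat F=\Sigma-E_1-E_2$, and the class $E_1-E_2$ is supported in the second piece. Choose the bundle so that $E_1$ and $\widehat F$ are odd. By the previous paragraph, the coefficient of each power of $s$ in
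$$\Is\big(\widetilde W,e^{t\widehat F+s(E_1-E_2)}\big)$$
is a polynomial in $t$. By the blow-up formula, this series equals
$$\pm\tfrac12f(t)\,e^{-t^2-s^2}\big(\varphi(2s)-\varphi(2t)\big),$$
where $\varphi=\cosh$ if $E_2$ is odd and $\varphi=\sinh$ otherwise. So both $f(t)e^{-t^2}$ and $f(t)e^{-t^2}\varphi(2t)$ are polynomials. This forces $f=0$. In particular, $\Is(W_2)=0$, and the statement follows from Lemma \ref{lem: instanton facts} part (1).
\end{proof}

In Heegaard Floer theory, we need a statement in the opposite direction.

\begin{lem}\label{lem: HF nonzero}
Suppose $J\subset Z$ bounds a genus-two Seifert surface $F$. Suppose $L$ is a framed link disjoint from $F$ such that some map $F_{L,\mathfrak s}$ is nonzero. Suppose that, after surgery on $L$, the surface $F$ lies in a ball and its boundary is a knot with $\tau=2$. Then
$$\dim\HF(Z_3(J))<\dim\HF(Z_2(J))+\dim\HF(Z).$$
\end{lem}
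\begin{proof}
Consider a knot in $S^3$ with genus two and $\tau=2$. In its mapping cone \cite{OS08}, the map $\hat v_s$ is zero on homology for $s\le1$ and is an isomorphism for $s\ge2$, and $\hat h_s$ behaves like $\hat v_{-s}$. So, for the $2$-surgery, the inclusion of $\widehat B_s$ is nonzero on homology exactly when $s=1$. In other words, exactly one spin$^c$ structure on the trace induces a nonzero map.

Give $J$ the framing $2$, and let $\Sigma$ be the capped surface. Attach $L$ first and then $J$. By Lemma \ref{lem: HF facts}, there is a spin$^c$ structure $\mathfrak t$ on $W_{J\cup L}$ such that the map for $\mathfrak t+k\operatorname{PD}[\Sigma]$ is nonzero exactly when $k=0$. Now attach $J$ first. These spin$^c$ structures all agree on the second trace. On $W_J$, they restrict to all the spin$^c$ structures with the given restrictions to the two ends. In both orders, the composition law has a single term. So every signed sum of the maps of $W_J$ is nonzero, and the statement follows from the exact triangle.
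\end{proof}

We will apply this lemma by means of the following operation. Suppose $A$ is one of the annuli in a plumbing, with core $c$. Let $c^+$ be the push-off of $c$ along the framing one greater than that of $A$, and give $c^+$ the framing for which $c$ is its longitude. At plumbing points, we push in a direction normal to the surface, using opposite sides for two cores that meet. We shrink the surface so that it misses $c^+$. After surgery on $c^+$, the curve $c$ bounds a disk, and $A$ is an unknotted annulus with framing $-1$, that is, a positive Hopf band. We call $c^+$ the \textbf{untying curve} of $A$.

\subsection{Two Borromean knots}
Let $S=\#^4S^1\times S^2$, and let $K\subset S$ be the connected sum of two Borromean knots \cite[Section 5]{LY22}. It is the binding of the genus-two open book with trivial monodromy, and it is diffeomorphic to its mirror. The page is a plumbing of four annuli along a chain. Their cores $x_1,\dots,x_4$ are geometrically dual to four disjoint spheres. So the untying curves $x_i^+$ give cancelling handles. After surgery on them, $K$ becomes the torus knot $T_{2,5}$, inside a ball formed from the page and the four disks.

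\begin{cons}\label{cons: knot}
Let $Y$ be a manifold as in Theorem \ref{thm: nonvanishing}, and let $\gamma_1,\gamma_2,\gamma_3$ be a basis of $H_1(Y)$ modulo torsion. Let $Y_1=Y\#S^1\times S^2$, with new circle $\gamma_4$, and put $B=Y_1\#S$. Sliding the four handles of $S$ along the loops $\gamma_i$ gives a diffeomorphism $\sigma$ of $B$ with $\sigma_*x_i=x_i+\gamma_i$. Let $K'=\sigma(K)$. By general position, we may assume that the image of the page is disjoint from a neighborhood of $K$. Define
$$Z=B_{-2}(K).$$
Let $e$ be a $0$-framed meridian of $K$, so that $W_e$ is a cobordism from $Z$ back to $B$. Fix a very negative integer $m$, and let $C\subset Z$ be the push-off of $K$ along the framing $m$. We measure framings of $C$ and $K'$ in $B$.

Let $F\subset Z$ be obtained as follows. Take an annulus with core $C$ and framing $m+1$, and an annulus with core $K'$ and framing $3$. Bring them together along an arc and plumb them once. Then form the boundary connected sum with the fiber of a right-handed trefoil in a ball. Define $J=\partial F$.
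\end{cons}

\begin{prop}\label{prop: instanton side}
We have $\dim\Is(Z_3(J))=\dim\Is(Z_2(J))+\dim\Is(Z)$.
\end{prop}
\begin{proof}
Let $L=C\cup K'$, with framings $m$ and $2$. Pushing the two cores of the plumbing to suitable parallel copies of $F$ recovers $L$. So, by Lemma \ref{lem: plumbing}, it suffices to show that $\Is(W_L)=0$.

Let $W$ be the trace of $L\cup e$. We first show that $\Is(W,z)=0$ for all $z\in\A(W)$. Write $W=W_e\cup_BW'$. Since $K$, $K'$, and $C$ are null-homologous in $B$, the algebra $\A(W)$ is generated by $\A(W_e)$ and $\A(W')$.

The capped page of $K$ has square $2$ in $W_e$. By Lemma \ref{lem: tight}, the image of any map $\Is(W_e,z)$ is killed by every $x_i$. Since $\Is(B)$ is free over $\Lambda^*H_1(S)$, this image lies in $x_1x_2x_3x_4\Is(B)$. The capped page of $K'$ has square $2$ in $W'$. So any map $\Is(W',z')$ kills the image of each $x_i+\gamma_i$. Hence, for $y\in\Is(B)$,
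$$\Is(W',z')(x_1x_2x_3x_4\,y)=\Is(W',z')(\gamma_1\gamma_2\gamma_3\gamma_4\,y).$$
The right-hand side is zero, by Theorem \ref{thm: vanishing} and Lemma \ref{lem: instanton facts} part (3). This proves the assertion about $W$.

Now attach $L$ first. Sliding the surgery curve $K$ over $C$ turns it into a split unknot with framing $p=-2-m>0$, which has $e$ as a meridian. Thus $W=W_L\cup D_p$, and Lemma \ref{lem: sphere} gives $\Is(W_L)=0$.
\end{proof}

\begin{prop}\label{prop: HF side}
If $m$ is sufficiently negative, then $\dim\HF(Z_3(J))<\dim\HF(Z_2(J))+\dim\HF(Z)$.
\end{prop}
\begin{proof}
Let $L$ consist of $e$, the four curves $\sigma(x_i^+)$, and the untying curve $C^+$ of the first annulus of $F$. We check the hypotheses of Lemma \ref{lem: HF nonzero}.

After surgery on $L$, the knot $K'$ is a copy of $T_{2,5}$ in a ball, and the first annulus is a small positive Hopf band. So $F$ lies in a ball. Its boundary is the connected sum of the right-handed trefoil and the positively clasped $3$-twisted Whitehead double of $T_{2,5}$. The maximal Thurston-Bennequin number of $T_{2,5}$ is $3$, so this double has $\tau=1$ \cite{LN06}. Hence the connected sum has $\tau=2$.

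It remains to find a nonzero map for $L$. We attach the handles in three stages.

{\bf Stage 1}. Apply Lemma \ref{lem: HF nonzero} to $K\subset S$ and the cancelling handles $x_i^+$, and then reverse orientations. We get
$$\dim\HF(S_{-3}(K))<\dim\HF(S_{-2}(K))+\dim\HF(S).$$
So the map $\HF(S_{-2}(K))\to\HF(S)$ in the exact triangle is nonzero. Its image is a nonzero submodule of the exterior algebra, and therefore contains $x_1x_2x_3x_4\HF(S)$. By the K\"unneth formula, the sum of the images of the maps of $W_e$ contains $x_1x_2x_3x_4\HF(B)$.

{\bf Stage 2}. The handles $\sigma(x_i^+)$ are cancelling, so they give a surjection $\Phi:\HF(B)\to\HF(Y_1)$. In their trace, $x_i$ is homologous to $-\gamma_i$. Hence
$$\Phi(x_1x_2x_3x_4\,y)=\gamma_1\gamma_2\gamma_3\gamma_4\,\Phi(y),$$
where the $\gamma_i$ form a rational basis for the first homology of the outgoing end. By Theorem \ref{thm: nonvanishing}, this is nonzero for some $y$.

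{\bf Stage 3}. In $Y_1$, the curve $C^+$ is a null-homologous knot with framing $m+2$, and its isotopy class does not depend on $m$. By the large surgery theorem \cite[Theorem 4.1]{OS04c}, if $m$ is sufficiently negative, then each spin$^c$ summand of $\HF(Y_1)$ is sent isomorphically onto a spin$^c$ summand by one of the maps of this handle. This does not depend on orientations, since a map of finitely generated free complexes over $\Z$ that is a quasi-isomorphism mod $2$ is also one over $\C$.

Thus some composition of maps from the three stages is nonzero. By Lemma \ref{lem: HF facts} part (2), so is some $F_{L,\mathfrak s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take $Z$ and $J$ from Construction \ref{cons: knot}, and combine Propositions \ref{prop: instanton side} and \ref{prop: HF side}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
Both dimensions are multiplicative under connected sum, and both equal $2$ for $S^1\times S^2$. So a manifold that violates (\ref{eq: conj}) has an irreducible summand that violates it. Connected sums of many copies of this summand give the second statement.
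\end{proof}

\end{document}
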